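\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathbb Y}
\newcommand{\DD}{\mathbb D}
\newcommand{\bK}{{\bf K}}
\newcommand{\tv}{{\mathfrak v}}
\newcommand{\vF}{{\rm v}_{\rm F}}
\newcommand{\VV}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\Ll}{\mathscr L}
\newcommand{\Di}{\mathcal D}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathscr X}
\newcommand{\var}{\vartheta}
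\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{{\rm tr}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\avg}{\frac1{|I|}\int_I}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title{Scattering along bent edges and the valley Hall effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transmission of waves along bent line defects in time-reversal invariant honeycomb media. The bulk is a continuum Schr\"odinger operator with Dirac points. A parity-breaking perturbation of size $\delta$ opens a gap and changes sign across a domain wall. A straight wall of zigzag type carries two counter-propagating edge states, one for each Dirac point (valley). No topological invariant prevents one from scattering into the other, yet they are observed to turn sharp corners with almost no reflection.

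We prove this for walls of arbitrary shape, sharp or smooth, whose ends are of zigzag type. We construct the scattering matrix and show that the entries which change the valley are at most $C\delta^2\A$, on average over the energy. Here $\A$ measures the area on which the medium fails to be locally invariant along a zigzag-type direction, and $C$ does not depend on the wall. Thus a corner costs $O(\delta^2)$, an arbitrary arc costs $O(\delta^2)$ per unit length, and zigzag segments cost nothing. The bound is attained throughout the range $1\lesssim\A\lesssim\delta^{-2}$. Smoothing the wall over $h^{-1}$ periods gains a factor $O(h^\infty)$, which is exponentially small in Gevrey classes.

The proof rests on a trace norm estimate for the commutator of the Hamiltonian with a valley operator built from lattice translations. It also gives the selection rule at junctions of walls, and it proves the conjecture of Drouot and Weinstein that the splitting of armchair edge states is $O(\delta^\infty)$.
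\end{abstract}

\maketitle

\section{Introduction}

Guiding a wave around a corner without reflecting it is a basic problem of wave physics. An interface between insulators with different Chern numbers can solve it, by carrying waves in one direction only. This requires breaking time-reversal symmetry, which is difficult in optics and acoustics. The \emph{valley Hall effect} is a widely used substitute. One breaks the inversion symmetry of a honeycomb medium in opposite ways on the two sides of a curve, the \emph{domain wall}. The wall then carries two edge states. They travel in opposite directions, and their quasimomenta lie near two different Dirac points, or \emph{valleys} \cite{MBM}.

Simulations and experiments show these waves passing sharp corners with very little reflection \cite{QJNM,MS,Sha}. Other experiments find strong backscattering in long, rough devices \cite{Ros}. The usual explanation is that the valley is almost, but not exactly, conserved. The purpose of this paper is to prove that it is, and to find the size of the error.

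The mathematical theory has mostly concerned straight walls. Fefferman, Lee-Thorp and Weinstein \cite{FLW16} constructed edge states along zigzag-type edges, and Drouot \cite{D19} showed how to find all of them. Drouot and Weinstein \cite{DW} treated every rational edge and identified the valley Hall effect with the link between valley and direction of travel. Sharp straight interfaces are studied in \cite{LLQZ}, and irrational ones in \cite{AW}.

The only earlier theorem on a bent valley Hall wall that we know is due to Ammari and Qiu \cite{AQ}. They consider a divergence form operator and a single corner of angle $2\pi/3$, for which the structure has a reflection symmetry. Outside a finite set of frequencies, they show that there are two propagating modes and no corner mode, and they describe the far field. We address the complementary question of how much of an incident wave is reflected. Our results are as follows.
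\begin{itemize}
\item For walls of any shape with zigzag-type ends, including junctions, the wave operators exist and are complete. The intervalley entries of the scattering matrix obey a bound whose constant is independent of the geometry (Theorem \ref{main}).
\item Bends therefore transmit almost perfectly. Smooth walls do so over exponentially long distances (Corollary \ref{bends}).
\item The bound is optimal. We compute the reflection by a weak defect to leading order (Theorem \ref{born} and Corollary \ref{optimal}).
\item For every slowly varying mass, the valley is conserved for times that exceed all powers of $\delta^{-1}$. This settles a conjecture in \cite[\S5.2.2]{DW} on armchair edges (Theorem \ref{lifetime} and Corollary \ref{armchair}).
\end{itemize}

\subsection{Honeycomb operators and valleys}
Let $H^0=-\Delta+V$ on $L^2(\R^2)$, where $V$ is a honeycomb potential: it is smooth, real, even, invariant under rotation by $2\pi/3$, and periodic with respect to the equilateral lattice $\Lambda$. Generically, two dispersion surfaces of $H^0$ meet in cones over the vertices $\bK$ and $\bK'=-\bK$ of the Brillouin zone, at an energy $E_D$ \cite{FW}. We assume that this energy is attained nowhere else.

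Let $W$ be smooth, real, odd and $\Lambda$-periodic. Generically $H^0\pm\delta W$ have a gap of width about $2\var\delta$ around $E_D$, for some $\var>0$. We work in an energy window inside this gap,
\begin{equation}\label{window}
I=(E_D-a\delta,\ E_D+a\delta).
\end{equation}
For sharp walls, $a$ can be any number less than $\var$.

\subsection{The scattering problem for bent edges}
We consider
\begin{equation}\label{H}
H=H^0+\delta Q,\qquad Q\in L^\infty(\R^2,\R).
\end{equation}
The basic example is $Q=mW$, where $m=\pm1$ on the two sides of a curve. We require only that, near infinity, the wall consist of finitely many straight rays, the \emph{leads}. Each lead is parallel to a lattice vector $\tv$ of \emph{zigzag type}, which means that $\bK\cdot\tv\notin2\pi\Z$. In a bounded region, of any size, $Q$ is arbitrary.

At each energy in $I$, a lead carries one incoming and one outgoing mode, and these belong to opposite valleys. With two leads, a wave that enters along one of them is either transmitted, keeping its valley, or reflected, changing it. We write $r(E)$ for the reflection amplitude.

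\subsection{Summary of main results}
Suppose that the wall is a curve made of $N_c$ pieces. Some are straight and parallel to vectors in a fixed finite set of zigzag type. The others are arbitrary arcs, of total length $L$ in lattice units. We prove that
\begin{equation}\label{intro1}
\avg|r(E)|\,dE\ \le\ C\delta^2(N_c+L).
\end{equation}
The constant does not depend on the shape of the wall or on the lengths of the straight pieces. If the wall is mollified over $h^{-1}\lesssim\delta^{-1}$ periods by a function of Gevrey class $\beta>1$, then
\begin{equation}\label{intro2}
\avg|r(E)|\,dE\ \le\ C\delta^2(N_c+L)\exp\big(-ch^{-1/\beta}\big).
\end{equation}
The domain walls of \cite{FLW16,DW} have $h\sim\delta$. Both estimates are cases of Theorem \ref{main}, in which $N_c+L$ is replaced by a quantity $\A(Q)$ defined for all $Q$.

The results have limits that we state at once. The estimates are averages in $E$. We do not claim them at every energy, and in this generality we expect narrow resonant peaks. In particular they do not contain the fixed-frequency statements of \cite{AQ}. We take $\delta$ small, and defects are $O(\delta)$ in the supremum norm. We make no assertion about the singular spectrum of $H$.

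\subsection{Dynamical perspective}
Consider an incoming wave packet with normalized energy profile $f$, where $|f|^2\le C/|I|$. Its reflection probability is $\int_I|r|^2|f|^2dE$, which is $O(\delta^2(N_c+L))$ by \eqref{intro1}. By Chebyshev's inequality, the transmission probability is at least $1-C\eta^{-2}\delta^4(N_c+L)^2$ outside a set of energies of relative measure $\eta$.

The power $\delta^2$ has a simple origin. An edge state has width $\delta^{-1}$, so its intensity at unit flux is $O(\delta)$, and a defect has strength $\delta$. The difficulty is that a bend is not a weak defect. It changes the mass by the size of the gap on an unbounded region, and it can trap waves.

Several of our conclusions were predicted by physicists. Shah, Marquardt and Peano \cite{SMP} describe backscattering at smooth walls as tunneling in the Brillouin zone. The selection rule at junctions appears in \cite{QJNM} and was observed in \cite{Li}. A Born approximation argument that no reciprocal waveguide is immune to all defects is given in \cite{Hu}. Effective models of valley coupling are derived formally in \cite{BCMQ}.

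\subsection{A topological perspective}
When time reversal is broken, transport along curved edges is protected by an index \cite{DZ,DSZ}. The same holds for Dirac operators with a single valley. For their dynamics along curved walls see \cite{BBD,HXZ}, and for their scattering theory see \cite{CB,D26}. Scattering of magnetic edge states is treated in \cite{BG}.

For \eqref{H} both Chern numbers vanish, and so does the spectral flow \cite[\S1.5]{DW}. We replace the index by an approximate conservation law. On a straight zigzag-type edge, the valley is an exactly conserved function of the translation along the edge. Different directions give different operators, but these nearly agree on states with energy in $I$. We glue them into one operator $\Gamma$, and we show that the commutator $[H,\Gamma]$, restricted to $I$, has trace norm $O(\delta^3\A)$. This needs no resolvent estimate on the real axis, which is why the geometry can be arbitrary.

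\subsection{Organization of the paper}
In \S\ref{prelim} we recall Floquet--Bloch theory and two facts on trace class operators. In \S\ref{model} we state the hypotheses and define the edge operators. In \S\ref{straight} we find the modes of a straight lead. The main results are stated in \S\ref{results}. The core of the paper is the commutator estimate of \S\ref{commutator}. We apply it to the scattering matrix in \S\ref{scattering}, and we treat weak defects in \S\ref{weak}.

\subsection{Notation and conventions}
\begin{itemize}
\item $\Y$ is a fundamental cell of $\Lambda$, of area $1$. The dual lattice is $\Lambda^*$, the Brillouin zone is $\mathcal B$, and $\rho(k)=\dist(k,\{\bK,\bK'\}+\Lambda^*)$.
\item $D=-i\nabla$, $\lr x=(1+|x|^2)^{1/2}$, and $\DD(x,R)$ is the closed disk of center $x$ and radius $R$.
\item $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, and $\sigma(\xi)=\xi_1\sigma_1-\xi_2\sigma_2$.
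\item Inner products are linear in the second argument. We write $\|\cdot\|_{p\to q}$ for the norm from $L^p$ to $L^q$, and $\|\cdot\|_\tr$ for the trace norm.
\item Unless we say otherwise, constants $C,c>0$ depend only on $V,W$ and the parameters $\VV,M,\ell,a$ of \S\ref{model}. Terms $o(1)$ tend to zero with $\delta$, uniformly in all other data.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Floquet--Bloch theory}
See \cite{Kuc} for background. Let $L^2_k$ be the space of functions with $u(x+\lambda)=e^{ik\cdot\lambda}u(x)$ for $\lambda\in\Lambda$, identified with $L^2(\Y)$. The space $L^2(\R^2)$ is the direct integral of the $L^2_k$ over $k\in\R^2/\Lambda^*$. An operator $T$ that commutes with lattice translations has fibers $T_k$, and its block from the cell $\Y+\lambda'$ to the cell $\Y+\lambda$ is
\begin{equation}\label{block}
\frac1{|\mathcal B|}\int_{\mathcal B}e^{ik\cdot(\lambda-\lambda')}\,T_k\,dk.
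\end{equation}
If $\varphi$ is $\Lambda^*$-periodic, then $\varphi(D)$ has the scalar fibers $\varphi(k)$, so it commutes with every such $T$. By elliptic regularity and Sobolev embedding, uniformly in $k$,
\begin{equation}\label{sobolev}
\|u\|_{L^\infty}\le C\|u\|_{H^2(\Y)}\le C\big(\|u\|_{L^2_k}+\|(H^0_k-E_D)u\|_{L^2_k}\big).
\end{equation}

Let $\tv\in\Lambda$ be primitive. We denote by $\Ll^2_\zeta$ the functions with $u(x+\tv)=e^{i\zeta}u(x)$ that are square integrable over $\R^2/\Z\tv$. Then $L^2(\R^2)$ is the direct integral of the $\Ll^2_\zeta$, with measure $d\zeta/2\pi$. In turn, $\Ll^2_\zeta$ is the direct integral of the $L^2_k$ over the circle $\{k\cdot\tv=\zeta\bmod2\pi\}\subset\R^2/\Lambda^*$, which has length $2\pi|\tv|$.

\subsection{Trace class operators}
A bounded operator $X:L^2\to L^\infty$ has a kernel with $\|X(x,\cdot)\|_{L^2}\le\|X\|_{2\to\infty}$. Hence $|f|^{1/2}X$ is Hilbert--Schmidt for $f\in L^1$, and
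\begin{equation}\label{trace}
\|X_1^*fX_2\|_\tr\le\|X_1\|_{2\to\infty}\,\|X_2\|_{2\to\infty}\,\|f\|_{L^1}.
\end{equation}
We also use Pearson's theorem \cite[Theorem XI.7]{RS}. If $H_1,H_2$ are self-adjoint, $T$ is bounded and $H_1T-TH_2$ is trace class, then $e^{itH_1}Te^{-itH_2}\psi$ converges as $t\to\pm\infty$ for every $\psi$ in the absolutely continuous subspace of $H_2$.

\section{Honeycomb medium with a bent line defect}\label{model}

\subsection{Dirac points and the no-fold condition}
We make three hypotheses throughout.

\smallskip
\noindent{\bf (H1) Dirac points.} The kernel of $H^0_\bK-E_D$ has an orthonormal basis $\Phi_1,\Phi_2$ such that the matrix $\big(\lr{\Phi_i,2\xi\cdot D\Phi_j}\big)$ equals $\vF\,\sigma(\xi)$ for all $\xi\in\R^2$, with $\vF>0$.

\smallskip
\noindent{\bf (H2) No-fold condition.} If $E_D$ is an eigenvalue of $H^0_k$, then $\rho(k)=0$.

\smallskip
\noindent{\bf (H3) Non-degeneracy.} The matrix $\big(\lr{\Phi_i,W\Phi_j}\big)$ equals $\var\sigma_3$, with $\var>0$.

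\smallskip
Hypotheses (H1) and (H3) are those of \cite{DW}, up to the sign of $W$. Since our walls take all directions, (H2) is the omnidirectional form of the no-fold condition, as in \cite{AQ,AW}. Both (H1) and (H2) hold in the strong binding regime \cite{FLW18}.

For $z\in\C^2$ write $\Phi^\top z=z_1\Phi_1+z_2\Phi_2$. Define the isometry $\JJ_\xi:\C^2\to L^2_{\bK+\xi}$ by $\JJ_\xi z=e^{i\xi\cdot x}\Phi^\top z$.

\begin{lemma}\label{cone}
There is $r_0>0$ such that, for $0<|\xi|\le2r_0$ and $0\le\delta\le1$,
\begin{equation}\label{threshold}
\big\|(H^0_{\bK+\xi}-E_D-i\delta)^{-1}-\JJ_\xi\big(\vF\sigma(\xi)-i\delta\big)^{-1}\JJ_\xi^*\big\|\le C.
\end{equation}
Moreover $\|(H^0_k-E_D)^{-1}\|\le C/\rho(k)$ for all $k$.
\end{lemma}

\begin{proof}
Conjugation by $e^{i\xi\cdot x}$ turns the operator into $H^0_\bK-E_D+2\xi\cdot D+|\xi|^2-i\delta$. Split $L^2_\bK$ into $\Ran\JJ_0$ and its complement. The second diagonal block has a bounded inverse, and the off-diagonal blocks are $O(|\xi|)$. The Schur complement is therefore $\vF\sigma(\xi)-i\delta+O(|\xi|^2)$. Since $\|(\vF\sigma(\xi)-i\delta)^{-1}\|\le(\vF|\xi|)^{-1}$, this gives \eqref{threshold}. The last bound follows near $\bK$ by taking $\delta=0$, near $\bK'$ by complex conjugation, and elsewhere from (H2).
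\end{proof}

\subsection{Edge operators with leads}
Every zigzag-type direction contains exactly one primitive $\tv\in\Lambda$ with $\bK\cdot\tv=2\pi/3\bmod2\pi$. Fix a finite nonempty set $\VV$ of such vectors, for example the three standard zigzag directions. Fix also $M\ge\max(1,\|W\|_\infty)$, $\ell\ge0$ and
\begin{equation}\label{a}
0<a<a_*:=\var\exp(-2\ell\var/\vF).
\end{equation}

\begin{definition}\label{defstraight}
A \emph{straight edge} is a measurable function $m:\R^2\to[-1,1]$ such that
\[
m(x+\tv)=m(x),\qquad m(x)=\kappa\big(\delta(n\cdot x-b)\big)\ \text{ for }|n\cdot x-b|\ge M.
\]
Here $\tv\in\VV$, $n\perp\tv$ is a unit vector, $b\in\R$, and $\kappa$ is nondecreasing with $\kappa(s)=\sgn s$ for $|s|>\ell$.
\end{definition}

The case $\ell=0$ is a sharp wall. The freedom in the strip $|n\cdot x-b|<M$ allows the wall to follow the boundaries of lattice cells.

\begin{definition}\label{defleads}
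The operator \eqref{H} is an \emph{edge operator with $J$ leads} if $\|Q\|_\infty\le M$ and the following holds. There are straight edges $m_1,\dots,m_J$, unit vectors $e_j$ parallel to the corresponding $\tv_j$, and open arcs $O_j$ covering the unit circle, such that
\begin{itemize}
\item $O_j$ contains $e_j$, but contains neither $-e_j$ nor any $e_l$ with $l\ne j$;
\item $Q(x)=m_j(x)W(x)$ when $x/|x|\in O_j$ and $|x|$ is large enough.
\end{itemize}
We set $\nu_j=1$ if the region $m_j=1$ is on the left as one moves along $e_j$, and $\nu_j=-1$ otherwise.
\end{definition}

The signs $\nu_j$ alternate around the circle. For a single wall whose ends point at angles $0$ and $\theta\in(0,\pi]$, one takes the arcs $(-\pi,\theta)$ and $(0,\theta+\pi)$, slightly shortened.

We fix a smooth, real, odd, $2\pi$-periodic function $\gamma$ equal to $1$ near $2\pi/3$. For $\tv\in\VV$, the \emph{valley operator} is
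\begin{equation}\label{Gammav}
\Gamma_\tv=\gamma(\tv\cdot D),\qquad\Gamma_\tv u(x)=\sum_{p\in\Z}\gamma_p\,u(x+p\tv).
\end{equation}
The Fourier coefficients $\gamma_p$ are purely imaginary and decay rapidly. So $\Gamma_\tv$ is self-adjoint on $L^2$, bounded on $L^\infty$, and commutes with $H^0$. We shrink $r_0$ so that $r_0<\pi|\tv|$ and
\begin{equation}\label{flat}
\gamma(k\cdot\tv)=\pm1\ \text{ and }\ \rho(k)=|k\mp\bK|\qquad\text{for }|k\mp\bK|\le2r_0,\ \ \tv\in\VV.
\end{equation}

\subsection{The size of the defect}
Let $d_\tv(x)$ be the distance from $x$ to the essential support of $Q(\cdot+\tv)-Q$. We define
\begin{equation}\label{area}
d(x)=\max_{\tv\in\VV}d_\tv(x),\qquad\A(Q)=\int_{\R^2}\frac{dx}{(1+d(x))^3}.
\end{equation}
Thus $d(x)$ is the radius of the largest disk about $x$ on which the medium is invariant along some direction in $\VV$. For an edge operator with leads, $d(x)/|x|$ is bounded below at infinity, so $\A(Q)$ is finite.

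\begin{lemma}\label{geometry}
Let $\Sigma$ be a simple curve made of $N_c$ pieces. Each piece is either straight and parallel to a vector in $\VV$, or a rectifiable arc, and the arcs have total length $L$. Assume that the two end pieces are rays with different directions, and let $m=\pm1$ on the two sides of $\Sigma$.
\begin{itemize}
\item[(a)] $\A(mW)\le C(N_c+L)$.
\item[(b)] Let $m_h=m*h^2\varphi(h\,\cdot)$, where $0<h\le1$ and $\varphi$ is a probability density supported in the unit disk. Then $\A(m_hW)\le Ch^{-2}(N_c+L)$.
\item[(c)] Changing any $Q$ on $N'$ unit disks increases $\A(Q)$ by at most $CN'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be the union of the arcs and of the endpoints of the straight pieces. It is covered by $C(N_c+L)$ unit disks. Put $R=\dist(x,Z)$. Within distance less than $R$ of $x$, the curve consists of disjoint chords. If $c$ is small, two non-parallel lines with directions in $\VV$ that meet $\DD(x,cR)$ cross within distance $R/2$ of $x$. So all the chords that meet $\DD(x,cR)$ are parallel to one $\tv$. Hence $d(x)\ge cR-|\tv|$ for $mW$, and $d(x)\ge cR-|\tv|-h^{-1}$ for $m_hW$. Integration gives (a) and (b). In (c), the new function $d$ is at least the minimum of the old one and of the distance to the disks minus $C$.
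\end{proof}

\subsection{The regularity of the wall}
Let $w:[0,\infty)\to[1,\infty)$ be nondecreasing, with $w(0)=1$ and $w(t+t')\le w(t)w(t')$. Let $0<h\le1$.

\begin{definition}\label{regular}
We say that $Q$ is \emph{$(w,h)$-regular} if $Q=\sum_{p\ge0}Q_p$, where
\[
\supp\widehat{Q_p}\subset\Lambda^*+\DD(0,ph),\qquad\sum_{p\ge0}w(p)\|Q_p\|_\infty\le M.
\]
We then set $\eps=1/w(r_0/2h)$.
\end{definition}

The support condition is empty for large $p$. So every $Q$ with $\|Q\|_\infty\le M$ is regular with $w=1$ and $\eps=1$.

\begin{lemma}\label{smooth}
Let $Q(x)=f_1(hx)W(x)+f_2(hx)$, with $f_1,f_2$ independent of $h$ or uniformly bounded in the following classes.
\begin{itemize}
\item[(a)] If all derivatives of $f_1,f_2$ are bounded, then for each $N$ the function $Q$ is regular with $\eps\le C_Nh^N$.
\item[(b)] If $\|\partial^\alpha f_i\|_\infty\le M_0^{1+|\alpha|}(\alpha!)^\beta$ for all $\alpha$, with $\beta\ge1$, then $Q$ is regular with $\eps\le\exp(-ch^{-1/\beta})$.
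\end{itemize}
The constants, including the value of $M$ in Definition \ref{regular}, depend on these bounds and on $N$, but not on $h$.
\end{lemma}

\begin{proof}
Let $\psi$ be a Schwartz function of integral $1$ with $\supp\widehat\psi\subset\DD(0,1)$. Put $T_pf=f-f*p^2\psi(p\,\cdot)$ for $p\ge1$. Then $\|T_pf\|_\infty\le C_0p^{-1}\max_i\|\partial_if\|_\infty$, and so
\[
\|T_p^Nf\|_\infty\le(C_0/p)^N\max_{|\alpha|=N}\|\partial^\alpha f\|_\infty.
\]
The function $f-T_p^Nf$ has Fourier support in $\DD(0,p)$. It approximates $f$ within $O(p^{-N})$ in case (a). In case (b), the choice $N=\lfloor(p/eC_0M_0)^{1/\beta}\rfloor$ gives an error $O(\exp(-2cp^{1/\beta}))$ for some $c>0$. Write $f$ as the telescoping sum of these approximations. Then take $w(t)=(1+t)^{N-2}$ in case (a), and $w(t)=\exp(ct^{1/\beta})$ in case (b).
\end{proof}

\section{Straight edges and effective Dirac operators}\label{straight}

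Let $m$ be a straight edge and $H_\sharp=H^0+\delta mW$. Put $\tau=(n_2,-n_1)$, so that the region $m=1$ is on the left as one moves along $\tau$. For smooth $\kappa$, the spectrum of $H_\sharp$ near $E_D$ is described in \cite{FLW16,D19,DW}. We need a version that allows jumps and gives the group velocity, so we include a proof. It uses the threshold approximation \eqref{threshold}, in the manner of Birman and Suslina \cite{BS}.

\subsection{Spectra of effective Dirac operators}
On $L^2(\R,\C^2)$, let
\[
\Di(\mu)=\vF\sigma(n)D_s+\vF\mu\,\sigma(\tau)+\var\kappa(s)\sigma_3.
\]
Let $z_0\in\C^2$ be a unit vector with $\sigma(\tau)z_0=z_0$. Let $\alpha_0(s)$ be the positive multiple of $\exp\big(-\frac\var{\vF}\int_0^s\kappa\big)z_0$ that has norm $1$.

\begin{lemma}\label{dirac}
We have $\Di(\mu)\alpha_0=\vF\mu\,\alpha_0$, and $\|\Di(\mu)\alpha\|\ge a_*\|\alpha\|$ for $\alpha\perp\alpha_0$.
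\end{lemma}

\begin{proof}
Since $i\sigma(n)\sigma_3=\sigma(\tau)$, we have $\Di(0)=-i\sigma(n)\big(\vF\partial_s+\var\kappa\,\sigma(\tau)\big)$. This gives the first claim. The operator $\Di(0)$ anticommutes with $\sigma(\tau)$, so $\|\Di(\mu)\alpha\|\ge\|\Di(0)\alpha\|$. In an eigenbasis of $\sigma(\tau)$,
\[
\|\Di(0)\alpha\|^2=\|A_\kappa\alpha_+\|^2+\|A_\kappa^*\alpha_-\|^2,\qquad A_\kappa=\vF\partial_s+\var\kappa.
\]
By polar decomposition, it suffices to show that $\|A_\kappa^*f\|\ge a_*\|f\|$. For $\kappa=\sgn$,
\[
\|A_{\sgn}^*f\|^2=\vF^2\|f'\|^2+\var^2\|f\|^2+2\vF\var|f(0)|^2\ge\var^2\|f\|^2.
\]
In general $A_\kappa^*=e^\psi A_{\sgn}^*e^{-\psi}$ with $\psi'=\var(\kappa-\sgn)/\vF$. The oscillation of $\psi$ is at most $2\ell\var/\vF$, and the claim follows.
\end{proof}

\subsection{The modes of a straight edge}

\begin{proposition}\label{modes}
For $\delta$ small, there are solutions $\phi(E,x)$, $E\in\overline I$, of $H_\sharp\phi=E\phi$ with the following properties.
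\begin{itemize}
\item[(a)] $\phi(E,x)=e^{i\eta(E)\tau\cdot x}\phi_{\rm per}(E,x)$, where $\phi_{\rm per}$ is $\tv$-periodic in $x$, and
\[
\eta(E)=\bK\cdot\tau+O(\delta),\qquad\eta'(E)=1/\vF+o(1).
\]
Both $\eta$ and $\phi_{\rm per}$ are smooth in $E$. Each $E$-derivative of $\phi_{\rm per}$ is $O(e^{-c|n\cdot x|})$, with constants that may depend on $\delta$ and $m$.
\item[(b)] The maps $f\mapsto\int_If\phi\,dE$ and $f\mapsto\int_If\overline\phi\,dE$ are isometries from $L^2(I)$ to $L^2(\R^2)$. Their ranges are orthogonal, with sum $\Ran\one_I(H_\sharp)$.
\item[(c)] Write $\eta(E)=\bK\cdot\tau+\delta\mu$. Up to a unimodular factor depending on $E$, and uniformly in $x$,
\[
\phi(E,x)=\Big(\frac\delta{2\pi\vF}\Big)^{1/2}\Big(e^{i\delta\mu\tau\cdot x}\,\Phi(x)^\top\alpha_0\big(\delta(n\cdot x-b)\big)+o(1)\Big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
1. By Lemma \ref{cone}, $H_\sharp$ has no spectrum in $\overline I$ on $\Ll^2_\zeta$ unless $\zeta=\pm2\pi/3+O(\delta)$. Complex conjugation exchanges the two cases. So we work on $\Ll^2_\zeta$ with $\zeta=(\bK+\delta\mu\tau)\cdot\tv$ and $|\mu|\le C$. Its fibers have quasimomenta $\bK+\xi$, where $\xi=\delta\mu\tau+tn$ and $|t|\le\pi|\tv|$. Because $\tv$ is of zigzag type, this circle stays away from $\bK'$, and $\rho\ge c|t|$ on it.

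For $\alpha\in L^2(\R,\C^2)$, set $\alpha_\delta=\one_{[-r_0/\delta,r_0/\delta]}(D_s)\alpha$ and
\[
U\alpha(x)=(\delta/|\tv|)^{1/2}\,e^{i\delta\mu\tau\cdot x}\,\Phi(x)^\top\alpha_\delta\big(\delta(n\cdot x-b)\big).
\]
On the fiber with parameter $|t|\le r_0$, the map $U$ acts by $\JJ_\xi$. Hence $U^*U\alpha=\alpha_\delta$. Define
\[
\widehat H=\delta^{-1}(H_\sharp-E_D),\qquad\RR=(\widehat H-i)^{-1},\qquad g=(\Di(\mu)-i)^{-1},
\]
and let $\RR_0$ and $g_0$ be the same resolvents with the terms $mW$ and $\var\kappa\sigma_3$ removed. Lemma \ref{cone} gives $\RR_0=Ug_0U^*+O(\delta)$.

2. We claim that
\begin{equation}\label{mass}
\|U^*mWU-\var\kappa\sigma_3\|_{H^1\to H^{-1}}\le C\delta.
\end{equation}
Take $\alpha,\alpha'$ of norm $1$ in $H^1$. Then $U\alpha$ and $U\alpha'$ are $O(\delta^{1/2})$ in $L^\infty$. So the strip $|n\cdot x-b|<M$ contributes $O(\delta)$, and
\[
\lr{U\alpha',mWU\alpha}=\int_\R\kappa(s)\,\overline{\alpha'_\delta(s)}\cdot F(b+s/\delta)\,\alpha_\delta(s)\,ds+O(\delta).
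\]
Here $F(y)$ is the mean of the matrix $(\overline{\Phi_i}W\Phi_j)$ on the line $n\cdot x=y$. It is periodic, with mean $\var\sigma_3$ by (H3). The product of $\kappa$ with components of $\overline{\alpha'_\delta}$ and $\alpha_\delta$ has total variation at most $C$. An integration by parts therefore replaces $F$ by its mean, with error $O(\delta)$. Finally $\|\alpha-\alpha_\delta\|\le C\delta$, and likewise for $\alpha'$. This proves \eqref{mass}.

For any bounded $X$, the resolvent identity gives $\RR-X=(1-\RR mW)(\RR_0-X-\RR_0mWX)$. When $X=UgU^*$, the last factor equals
\[
Ug_0\,(\var\kappa\sigma_3-U^*mWU)\,gU^*+O(\delta)=O(\delta).
\]
Thus $\RR=UgU^*+O(\delta)$. Also $(1-U^*U)g=O(\delta)$. By the Stone--Weierstrass theorem,
\begin{equation}\label{calculus}
\|f(\widehat H)-Uf(\Di(\mu))U^*\|=o(1)\qquad\text{for each }f\in C_c(\R).
\end{equation}

3. Fix $a<a_1<a_2<a_*$. If $\supp f\subset(-a_*,a_*)$, then $f(\Di(\mu))=f(\vF\mu)\lr{\alpha_0,\cdot}\alpha_0$ by Lemma \ref{dirac}. Take $f=1$ on $[-a_2,a_2]$, and apply \eqref{calculus} to $f(x)$ and to $xf(x)$. We find that the spectral projection of $\widehat H$ on $[-a_2,a_2]$ has rank at most one. If there is an eigenvalue in this interval, it is $\vF\mu+o(1)$, and its normalized eigenfunction is $u=U\alpha_0+o(1)$, up to a phase. A function $f$ supported in $(-a_2,a_2)$ and equal to $1$ on $[-a_1,a_1]$ shows that the eigenvalue exists when $|\vF\mu|\le a_1$.

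The corresponding eigenvalue $E$ of $H_\sharp$ is simple and isolated, hence analytic in $\mu$. Both $u$ and $U\alpha_0$ are bounded in $H^1$, and $\tau\cdot D$ is symmetric. By first order perturbation theory and (H1),
\[
\frac{dE}{d(\delta\mu)}=\lr{u,2\tau\cdot Du}=\lr{U\alpha_0,2\tau\cdot DU\alpha_0}+o(1)=\vF+o(1).
\]
So $E$ is increasing in $\mu$ and takes every value in $\overline I$ once. Setting $\phi=(2\pi|dE/d\zeta|)^{-1/2}u$ gives (b) and the formulas for $\eta$.

4. The decay follows from the argument of Combes and Thomas \cite{CT}. The operators $(D+k)^2+V+\delta mW$ on $L^2(\R^2/\Z\tv)$ form an analytic family in $k\in\C^2$. The rank one Riesz projection $\pi(k)$ is analytic near the real points $k=\eta(E)\tau$, with values in operators from $L^2$ to $H^2$. For $\varphi$ of compact support and real $t$,
\[
e^{-itn\cdot x}\pi(k)\varphi=\pi(k+tn)\,e^{-itn\cdot x}\varphi.
\]
The right side continues analytically to small complex $t$. Hence $e^{\pm cn\cdot x}\pi(k)\varphi$ is smooth in $k$ with values in $H^2\subset L^\infty$. A smooth choice of the phase of $u$ completes (a).

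5. Let $y=u-U\alpha_0$, with the phase of Step 3. Then $\|y\|=o(1)$. Also $\|(H^0-E_D)y\|\le C\delta$, because $(H^0-E_D)\JJ_\xi=O(|\xi|)$. Apply \eqref{sobolev} on each fiber, and Lemma \ref{cone} on the fibers with $|t|\ge r$. The Cauchy--Schwarz inequality gives
\[
\|y\|_\infty\le Cr^{1/2}(\|y\|+\delta)+Cr^{-1/2}\delta.
\]
Letting $r/\delta$ tend to infinity slowly, we get $\|y\|_\infty=o(\delta^{1/2})$. Since $\|(\alpha_0)_\delta-\alpha_0\|_\infty=o(1)$ and $|dE/d\zeta|=\vF/|\tv|+o(1)$, this proves (c).
\end{proof}

\subsection{Incoming and outgoing wave packets}
The mode $\phi$ belongs to the valley $\bK$ and travels along $\tau$. The mode $\overline\phi$ belongs to $\bK'$ and travels along $-\tau$. For the $j$-th lead, let $H_j=H^0+\delta m_jW$. Let $F_j^+$ (outgoing) be the isometry in Proposition \ref{modes}(b) whose mode travels along $e_j$, and let $F_j^-$ (incoming) be the other one. By \eqref{Gammav} and Proposition \ref{modes}(a),
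\begin{equation}\label{label}
\Gamma_{\tv_j}F_j^\pm=\pm\nu_jF_j^\pm.
\end{equation}

\begin{lemma}\label{packets}
Let $f\in C_c^\infty(I)$ and $|t|,R\ge1$. The $L^2$ norm of $e^{-itH_j}F_j^\pm f$ outside the set
\[
\big\{x:\ \pm\sgn(t)\,e_j\cdot x\ge c|t|,\ \ |n_j\cdot x|\le R\big\}
\]
is at most $C_N|t|^{-N}+Ce^{-cR}$ for every $N$. The constants may depend on $f$, $\delta$ and $m_j$.
\end{lemma}

\begin{proof}
The region $|n_j\cdot x|>R$ contributes $Ce^{-cR}$, by Plancherel's theorem along $\tv_j$ and the decay of $\phi_{\rm per}$. The wave packet is an integral in $E$ whose phase has derivative $-t\pm\eta'(E)\,e_j\cdot x$. Where $\pm\sgn(t)\,e_j\cdot x<c|t|$, this has modulus at least $c(|t|+|e_j\cdot x|)$. Repeated integration by parts gives the bound.
\end{proof}

\section{Main results: scattering and conservation of the valley}\label{results}

We write $P=\one_I(H)$. For $f=(f_1,\dots,f_J)\in L^2(I,\C^J)$, the wave operators are
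\begin{equation}\label{wave}
\Omega^\pm f=\sum_{j=1}^J\ \lim_{t\to\pm\infty}e^{itH}e^{-itH_j}F_j^\pm f_j.
\end{equation}

\subsection{The scattering matrix}

\begin{theorem}[Valley Hall effect]\label{main}
Assume {\rm(H1)--(H3)}, and fix $\VV,M,\ell$ and $a$ as in \eqref{a}. There exist $\delta_0,C>0$ such that the following holds for $0<\delta<\delta_0$ and every edge operator with leads.
\begin{itemize}
\item[(a)] The wave operators exist and are isometries onto the absolutely continuous subspace of $H$ in $\Ran P$. Hence $S=(\Omega^+)^*\Omega^-$ is multiplication by a unitary $J\times J$ matrix $S(E)$.
\item[(b)] If $\nu_l=\nu_j$, then
\begin{equation}\label{mainbound}
\avg|S_{lj}(E)|\,dE\ \le\ C\,\delta^2\,\A(Q).
\end{equation}
\item[(c)] If moreover $Q$ is $(w,h)$-regular, then the right side of \eqref{mainbound} can be multiplied by $\eps^{1/2}$, with $C$ independent of $w$ and $h$.
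\end{itemize}
\end{theorem}

The entry $S_{lj}$ is the amplitude for entering along lead $j$ and leaving along lead $l$. By \eqref{label}, it changes the valley exactly when $\nu_l=\nu_j$. Number the leads in circular order. Then a wave entering along lead $j$ can leave along lead $l$ only if $l-j$ is odd, up to the error \eqref{mainbound}. At a crossing of four leads, it turns left or right. It neither returns nor continues to the opposite lead.

For two leads, unitarity gives $|S_{11}|=|S_{22}|$. We write $r=S_{11}$, and the transmission probability is $1-|r|^2$.

\begin{corollary}[Bends]\label{bends}
Let $m$ and $m_h$ be as in Lemma \ref{geometry}, and let $\delta$ be small.
\begin{itemize}
\item[(a)] The estimate \eqref{intro1} holds for $Q=mW$. If $Q$ is changed on $N'$ unit disks, keeping $\|Q\|_\infty\le M$, it holds with $N_c+L+N'$ in place of $N_c+L$.
\item[(b)] Suppose that $\ell>0$, that $\delta/\ell\le h\le1$, and that the mollifier $\varphi$ is of Gevrey class $\beta>1$. Then \eqref{intro2} holds for $Q=m_hW$, with constants that also depend on $\varphi$.
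\end{itemize}
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with Lemmas \ref{geometry} and \ref{smooth}. In (b), we have $m_h(x)=f_1(hx)$ with $\|\partial^\alpha f_1\|_\infty\le\|\partial^\alpha\varphi\|_{L^1}$. The ends of $m_h$ are straight edges because $h^{-1}\le\ell/\delta$. The factor $h^{-2}$ is absorbed by the exponential.
\end{proof}

A sharp wall thus transmits almost perfectly as long as $N_c+L\ll\delta^{-2}$. For $h=\delta/\ell$, the length may be as large as $\exp(c\delta^{-1/\beta})$. The arcs may include armchair segments, segments of irrational slope, and spirals.

\subsection{Weak defects and optimality}
Take $\ell=0$ and $m_\sharp(x)=\sgn(n\cdot x)$, where $n\perp\tv$ and $\tv\in\VV$. Let $\Phi_0=\Phi^\top z_0$, with $z_0$ as in \S\ref{straight}.

\begin{theorem}\label{born}
Let $Q=m_\sharp W+q$, where $\|Q\|_\infty\le M$, $\supp q\subset\DD(0,R)$ and $1\le R\le\delta^{-1}$. Then
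\[
\avg\bigg|\,|r(E)|-\frac{\var\,\delta^2}{\vF^2}\Big|\int_{\R^2}q\,\Phi_0^2\,dx\Big|\,\bigg|\,dE\ \le\ \delta^2R^2\big(C\delta R+o(1)\big).
\]
\end{theorem}

\begin{corollary}\label{optimal}
There are $R_0,c>0$ such that, for small $\delta$ and every $R\in[R_0,c/\delta]$, some $m:\R^2\to\{\pm1\}$ equal to $m_\sharp$ outside $\DD(0,R)$ satisfies
\[
\A(mW)\le CR^2,\qquad\avg|r(E)|\,dE\ \ge\ c\,\delta^2R^2.
\]
\end{corollary}

\begin{proof}
By (H3), $W\Phi_0$ is not identically zero. So the periodic function $|W||\Phi_0|^2$ has integral at least $cR^2$ over $\DD(0,R)$ when $R\ge R_0$. By considering the signs of the real and imaginary parts, we find $Z\subset\DD(0,R)$ with $|\int_Zm_\sharp W\Phi_0^2|\ge cR^2/4$. Reverse the sign of $m_\sharp$ on $Z$. Then apply Theorem \ref{born} and Lemma \ref{geometry}(c).
\end{proof}

So \eqref{mainbound} has the correct order, from defects of the size of one cell up to those that reflect a fixed fraction of the wave.

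\subsection{Lifetime of the valley and armchair edges}
The next result needs no leads.

\begin{theorem}\label{lifetime}
Fix any $a>0$ in \eqref{window}, and let $\tv\in\VV$. For small $\delta$, every real $(w,h)$-regular $Q$ and all $t\in\R$,
\[
\|(\Gamma_\tv^2-1)P\|\le C\eps,\qquad\big\|(e^{itH}\Gamma_\tv e^{-itH}-\Gamma_\tv)P\big\|\le C\delta\eps|t|.
\]
\end{theorem}

Now let $\tv_1$ be a primitive lattice vector of armchair type, that is, $\bK\cdot\tv_1\in2\pi\Z$. Let $\mathfrak K_2\perp\tv_1$ be a fixed nonzero vector, and let
\[
H^\delta=H^0+\delta\,\kappa(\delta\mathfrak K_2\cdot x)\,W,
\]
where $\kappa$ is real and tends to $\pm1$ at $\pm\infty$. By \cite[Corollary 5.3]{DW}, the eigenvalues of $H^\delta$ on $\Ll^2_0$ in the gap come in pairs. There is one pair at $E_D+\delta z+O(\delta^2)$ for each eigenvalue $z$ of the effective Dirac operator. It is conjectured in \cite[\S5.2.2]{DW} that the splitting of the pair with $z=0$, known to be $O(\delta^3)$, is $O(\delta^\infty)$.

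\begin{corollary}\label{armchair}
If all derivatives of $\kappa$ are bounded, then the two eigenvalues in each pair differ by $O(\delta^\infty)$. If $\kappa$ extends to a bounded holomorphic function in a strip about $\R$, as $\tanh$ does, they differ by $O(e^{-c/\delta})$.
\end{corollary}

We do not decide whether the splitting is nonzero.

\section{The commutator estimate}\label{commutator}

In this section $Q$ is $(w,h)$-regular, which includes the bounded case $\eps=1$. We proceed in three steps.
\begin{itemize}
\item[1.] We estimate the resolvent of $H^0$ away from the valleys, in $L^\infty$.
\item[2.] We deduce that states in $\Ran P$ are $O(\delta)$ pointwise, and that they concentrate at the valleys.
\item[3.] We glue the operators $\Gamma_\tv$ and estimate the commutator in trace norm.
\end{itemize}
The splitting into near and far quasimomenta comes from \cite{FLW16,DW}. Here it is applied in $L^\infty$, and to the spectral projection itself.

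\subsection{The resolvent away from the valleys}
Let $\varphi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<r\le r_0$, set
\[
\Pi_r=\varphi\big(\rho(D)/r\big),\qquad G_r=(1-\Pi_r)(H^0-E_D)^{-1}.
\]
Then $u=\Pi_ru+G_r(H^0-E_D)u$ for $u\in H^2$.

\begin{lemma}\label{far}
For every $N$,
\begin{gather}
\|\Pi_ru\|_\infty\le Cr\big(\|u\|_2+\|(H^0-E_D)u\|_2\big),\label{near}\\
|G_ru(x)|\le C_N\sum_{\lambda\in\Lambda}\lr{x-\lambda}^{-1}\lr{r(x-\lambda)}^{-N}\|u\|_{L^2(\Y+\lambda)},\label{kernel}\\
\|G_r\|_{2\to2}+\|G_r\|_{\infty\to\infty}\le C/r.\label{Gr}
\end{gather}
\end{lemma}

\begin{proof}
The set $\{\rho\le2r\}$ has area $O(r^2)$ in $\R^2/\Lambda^*$. So \eqref{near} follows from \eqref{sobolev} and the Cauchy--Schwarz inequality.

By Lemma \ref{cone} and \eqref{sobolev}, $((D+k)^2+V-E_D)^{-1}$ has norm at most $C/\rho(k)$ from $L^2$ to $H^2$ on $\R^2/\Lambda$. Differentiating it in $k$, we obtain
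\[
\big\|\partial_k^\alpha(H^0_k-E_D)^{-1}\big\|_{L^2(\Y)\to L^\infty(\Y)}\le C_\alpha\,\rho(k)^{-1-|\alpha|}.
\]
Split $1-\Pi_r$ into smooth dyadic pieces on which $\rho\sim r'$, where $r'=2^ir\le r_0$. Integration by parts in \eqref{block} bounds the blocks of each piece of $G_r$ by $C_Nr'\lr{r'(\lambda-\lambda')}^{-N-2}$. Summing over $r'$ gives \eqref{kernel}. Summing \eqref{kernel} over $\lambda$ gives the $L^\infty$ bound in \eqref{Gr}, and Lemma \ref{cone} gives the $L^2$ bound.
\end{proof}

\subsection{The spectral projection}
Let $\XX$ be the Banach space of operators $X:L^2\to L^2\cap L^\infty$, with norm
\[
\|X\|_\XX=\|X\|_{2\to2}+\delta^{-1}\|X\|_{2\to\infty}.
\]
We have $P\in\XX$, because $\Ran P\subset H^2$. Put $B=(H-E_D)P$. Then $\|B\|\le a\delta$ and
\begin{equation}\label{eqP}
(H^0-E_D)P=PB-\delta QP.
\end{equation}

\begin{proposition}\label{proj}
For any fixed $a>0$, small $\delta$ and $\tv\in\VV$,
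\begin{gather}
\|P\|_{2\to\infty}+\|\nabla P\|_{2\to\infty}\le C\delta,\label{Linf}\\
\big\|[Q,\Gamma_\tv]P\big\|_\XX+\big\|(\Gamma_\tv^2-1)P\big\|_\XX\le C\eps.\label{concentration}
\end{gather}
\end{proposition}

\begin{proof}
1. Take $r=C_1\delta$, where $C_1$ is a large constant. By \eqref{eqP},
\[
P=\Pi_rP+\sum_{p\ge0}\TT_pP,\qquad\TT_0X=G_r(XB-\delta Q_0X),\qquad\TT_pX=-\delta G_rQ_pX\quad(p\ge1).
\]
By \eqref{Gr}, the norms of the maps $\TT_p$ on $\XX$ satisfy $\sum_pw(p)\|\TT_p\|\le C(a+M)/C_1$. We fix $C_1$ so that this is at most $1/2$. By \eqref{near}, $\|\Pi_rP\|_\XX\le C$.

Expand $P$ in a Neumann series. Let $P_p$ be the sum of the terms $\TT_{p_1}\cdots\TT_{p_i}\Pi_rP$, $i\ge0$, with $p_1+\dots+p_i=p$. Since $w$ is submultiplicative,
\begin{equation}\label{graded}
P=\sum_{p\ge0}P_p,\qquad\sum_{p\ge0}w(p)\|P_p\|_\XX\le2\|\Pi_rP\|_\XX\le C.
\end{equation}
In particular $\|P\|_{2\to\infty}\le C\delta$. Then $\|\Delta P\|_{2\to\infty}\le C\delta$ by \eqref{eqP}. The inequality $\|\nabla u\|_\infty\le C(\|u\|_\infty+\|\Delta u\|_\infty)$ completes \eqref{Linf}.

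2. Consider functions whose Fourier transform is supported in $\{\rho\le t\}$. The operator $G_r$ preserves this condition, and multiplication by $Q_p$ increases $t$ by at most $ph$. So the functions in $\Ran P_p$ have Fourier support in $\{\rho\le2r+ph\}$.

Take $\delta$ so small that $2r\le r_0/2$, and suppose that $p+p'\le r_0/2h$. A function $u\in\Ran P_p$ splits as $u_++u_-$, where $u_\pm$ and $Q_{p'}u_\pm$ have Fourier support within distance $r_0$ of $\pm\bK+\Lambda^*$. By \eqref{flat}, $\Gamma_\tv$ acts on both of these functions as $\pm1$. Thus $[Q_{p'},\Gamma_\tv]P_p=0$ and $(\Gamma_\tv^2-1)P_p=0$. For all other pairs we have $w(p)w(p')\ge1/\eps$. Summing with the help of \eqref{graded} gives \eqref{concentration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifetime}]
We have $[H,\Gamma_\tv]=\delta[Q,\Gamma_\tv]$. Differentiate $e^{itH}\Gamma_\tv e^{-itH}P$ in $t$ and apply \eqref{concentration}.
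\end{proof}

\begin{proof}[Proof of Corollary \ref{armchair}]
1. Lemma \ref{smooth} applies with $h=\delta$. It gives $\eps=O(\delta^N)$ for each $N$ in the first case, and $\eps\le e^{-c/\delta}$ in the second, by Cauchy's estimates. Choose $a$ so large that the middle half of $I$ contains the gap. Let $f\in C_c(I,[0,1])$ be equal to $1$ on that middle half.

By \eqref{concentration}, the operators $[Q,\Gamma_\tv]f(H^\delta)$ and $(\Gamma_\tv^2-1)f(H^\delta)$ have norm $O(\eps)$. They commute with translation by $\tv_1$. After the usual conjugation by a plane wave, their fibers on $\Ll^2_\zeta$ are norm continuous in $\zeta$. So the same bounds hold on $\Ll^2_0$.

2. Let $E$ be one eigenvalue of a pair. Since $\Ll^2_0$ is invariant under complex conjugation, $E$ has a real normalized eigenfunction $u$. The function $\Gamma_\tv u$ is purely imaginary by \eqref{Gammav}, while $\lr{u,\Gamma_\tv u}$ is real. Hence $\Gamma_\tv u\perp u$. By Step 1,
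\[
\|\Gamma_\tv u\|^2\ge1-C\eps,\qquad\|(H^\delta-E)\Gamma_\tv u\|\le C\delta\eps.
\]
So the restriction of $H^\delta$ to $u^\perp$ has spectrum within $C\delta\eps$ of $E$. The rest of the spectrum is at distance at least $c\delta$ from the pair, so this must be the other eigenvalue of the pair.
\end{proof}

\subsection{Gluing the valley operators}
If $Q$ is $\tv$-periodic for some $\tv\in\VV$, we set $\chi_\tv=1$ and $\chi_{\tv'}=0$ for $\tv'\ne\tv$. Otherwise each $d_\tv$ is finite and $1$-Lipschitz. In that case we partition $\R^2$ into measurable sets $Z_\tv$ on which $d_\tv=d$. We let $\chi_\tv$ be the convolution of $\one_{Z_\tv}$ with a fixed smooth probability density supported in the unit disk. Then the derivatives of $\chi_\tv$ are bounded by absolute constants, and
\begin{equation}\label{partition}
\sum_{\tv\in\VV}\chi_\tv=1,\qquad d_\tv\ge d-2\ \text{ on }\supp\chi_\tv.
\end{equation}
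The glued valley operator is
\[
\Gamma=\sum_{\tv\in\VV}\chi_\tv\Gamma_\tv.
\]
It is bounded on $L^2$ and on $H^2$.

\begin{proposition}\label{key}
For small $\delta$, we have $\ \big\|P[H,\Gamma]P\big\|_\tr\le C\,\delta^3\,\eps^{1/2}\A(Q)$.
\end{proposition}

\begin{proof}
In the periodic case the commutator vanishes. Otherwise, put $\omega_\tv=(1+d_\tv)^3$.

1. By \eqref{Gammav},
\[
[Q,\Gamma_\tv]u(x)=\sum_{p\in\Z}\gamma_p\big(Q(x)-Q(x+p\tv)\big)\,u(x+p\tv).
\]
For almost every $x$, the terms with $|p\tv|<d_\tv(x)$ vanish. By \eqref{Linf} and the decay of $\gamma_p$, we get $|[Q,\Gamma_\tv]Pu(x)|\le C\delta\,\omega_\tv(x)^{-2}\|u\|_2$. The geometric mean of this bound and \eqref{concentration} is
\begin{equation}\label{first}
\big\|\omega_\tv[Q,\Gamma_\tv]P\big\|_{2\to\infty}\le C\delta\,\eps^{1/2}.
\end{equation}

2. Let $A=\Gamma_\tv-\Gamma_{\tv'}$ and $\omega=\min(\omega_\tv,\omega_{\tv'})$. We claim that this difference gains a further factor of $\delta$:
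\begin{equation}\label{second}
\|\omega AP\|_{2\to\infty}\le C\delta^2\eps^{1/2}.
\end{equation}
By \eqref{flat}, $\Pi_{r_0}A=0$. Since $A$ commutes with $H^0$, equation \eqref{eqP} gives
\[
AP=G_{r_0}\big(APB-\delta QAP+\delta[Q,A]P\big).
\]
For $R\ge1$, the weight $\omega_R=\min(\omega,R)$ satisfies $\omega_R(x)\le(1+|x-y|)^3\omega_R(y)$. By \eqref{kernel}, $\omega_RG_{r_0}\omega_R^{-1}$ is bounded on $L^\infty$, uniformly in $R$. Using \eqref{first} for $\tv$ and for $\tv'$, we obtain
\[
\|\omega_RAP\|_{2\to\infty}\le C\delta\,\|\omega_RAP\|_{2\to\infty}+C\delta^2\eps^{1/2}.
\]
The left side is finite. We absorb the first term on the right and let $R\to\infty$. This proves \eqref{second}.

3. Since $\sum_\tv\chi_\tv=1$, we have $\sum_\tv[-\Delta,\chi_\tv]=0$. Therefore
\begin{equation}\label{decomp}
[H,\Gamma]=\delta\sum_\tv\chi_\tv[Q,\Gamma_\tv]+\sum_{\tv,\tv'}[-\Delta,\chi_\tv]\,\chi_{\tv'}\,(\Gamma_\tv-\Gamma_{\tv'}).
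\end{equation}
Multiply by $P$ on both sides. A term of the first sum becomes $\delta X_1^*fX_2$, with
\[
X_1=P,\qquad f=\chi_\tv\,\omega_\tv^{-1},\qquad X_2=\omega_\tv[Q,\Gamma_\tv]P.
\]
A term of the second sum becomes $X_1^*fX_2$, with
\[
X_1=-[-\Delta,\chi_\tv]P,\qquad f=\one_{\supp\chi_\tv}\,\chi_{\tv'}\,\omega^{-1},\qquad X_2=\omega AP.
\]
In both cases $\|X_1\|_{2\to\infty}\le C\delta$ by \eqref{Linf}, and $\|f\|_{L^1}\le C\A(Q)$ by \eqref{partition}. The proposition follows from \eqref{trace}, \eqref{first} and \eqref{second}.
\end{proof}

\section{The scattering matrix}\label{scattering}

\subsection{Proof of Theorem \ref{main}(a)}
Here $\delta$ and $Q$ are fixed, and constants may depend on them.

1. Let $f\in C_c^\infty(I)$, and apply Lemma \ref{packets} with $R$ a small multiple of $|t|$. As $t\to\pm\infty$, the packet $e^{-itH_j}F_j^\pm f$ is $O(|t|^{-\infty})$ outside the region where $Q=m_jW$. By Cook's criterion, the limits \eqref{wave} exist. Packets on different leads separate, so $\Omega^\pm$ are isometries. They intertwine multiplication by $E$ with $H$. Hence their ranges lie in the absolutely continuous part of $\Ran P$.

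2. Take a smooth partition of unity $\theta_1,\dots,\theta_J$ on $\R^2$ such that, for $|x|\ge1$, the function $\theta_j$ is homogeneous of degree $0$ and supported in the cone over $O_j$. By Definition \ref{defleads}, $\theta_j=1$ in a conic neighborhood of $e_j$ and $\theta_j=0$ in a conic neighborhood of $-e_j$. So $|n_j\cdot x|\ge c|x|$ on $\supp\nabla\theta_j$ near infinity. We have
\begin{equation}\label{intertwine}
H_j\theta_j-\theta_jH=[-\Delta,\theta_j]+\delta\,\theta_j(m_jW-Q),
\end{equation}
and the last term has compact support.

Let $P^{(j)}=\one_I(H_j)$. By Proposition \ref{modes}, $e^{c|n_j\cdot x|}P^{(j)}$ is bounded from $L^2$ to $L^\infty$. The coefficients of \eqref{intertwine}, multiplied by $e^{-c|n_j\cdot x|}$, are integrable. By \eqref{trace} and \eqref{Linf}, the operator $P^{(j)}(H_j\theta_j-\theta_jH)P$ is trace class.

The coefficients of \eqref{intertwine} also tend to zero at infinity. So $g(H_j)\theta_j-\theta_jg(H)$ is compact for $g(x)=(x\pm i)^{-1}$. By the Stone--Weierstrass theorem, it is compact for all $g\in C_c(\R)$.

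3. Let $\psi$ be an absolutely continuous vector for $H$ such that $\psi=g(H)\psi$ for some $g\in C_c(I)$. Such vectors are dense in the subspace considered. By Pearson's theorem, the limit
\[
\psi_j=\lim_{t\to+\infty}e^{itH_j}P^{(j)}\theta_je^{-itH}\psi
\]
exists. Since $e^{-itH}\psi$ tends to zero weakly,
\[
(1-P^{(j)})\theta_je^{-itH}\psi=(1-P^{(j)})\big(\theta_jg(H)-g(H_j)\theta_j\big)e^{-itH}\psi\ \longrightarrow\ 0.
\]
Thus $\theta_je^{-itH}\psi-e^{-itH_j}\psi_j\to0$.

As $t\to+\infty$, an incoming packet $e^{-itH_j}F_j^-f$ moves towards $-e_j$, where $\theta_j$ vanishes. By Lemma \ref{packets}, $\lr{F_j^-f,\psi_j}=0$. So $\psi_j=F_j^+f_j$ for some $f_j$, by Proposition \ref{modes}(b). Summing over $j$ gives $\psi=\Omega^+(f_1,\dots,f_J)$. The argument for $\Omega^-$ is the same. Hence $S$ is unitary and commutes with multiplication by $E$, so it is given by unitary matrices $S(E)$. \qed

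\subsection{Proof of Theorem \ref{main}(b) and (c)}
1. We first show that $\Gamma$ measures the valley far along each lead. Fix $j$ and $R$, and consider points $x$ with $|n_j\cdot x|\le R$ and $e_j\cdot x\to+\infty$. At these points $d_{\tv_j}(x)\to\infty$.

If $\tv\ne\tv_j$, then $d_\tv(x)$ stays bounded. Indeed, a fixed multiple of $\tv$ carries a cell on which $Q=W$ to a cell on which $Q=-W$. Both cells can be taken within a bounded distance of $x$, and $W\not\equiv0$. It follows from the construction of $\chi_\tv$ that $\chi_\tv$ vanishes on the far part of this half-strip.

Let $u(t)=e^{-itH_j}F_j^\pm f$. By Lemma \ref{packets}, for $\tv\ne\tv_j$ and each $\lambda\in\Lambda$, the function $\chi_\tv\,u(t,\cdot+\lambda)$ tends to zero in $L^2$ as $t\to\pm\infty$. The series \eqref{Gammav} converges absolutely. Hence
\[
(\Gamma-\Gamma_{\tv_j})u(t)=\sum_{\tv\ne\tv_j}\chi_\tv(\Gamma_\tv-\Gamma_{\tv_j})u(t)\ \longrightarrow\ 0.
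\]
Let $\nu=\operatorname{diag}(\nu_1,\dots,\nu_J)$. By \eqref{label} and density, for all $f\in L^2(I,\C^J)$,
\begin{equation}\label{asymptotic}
\lim_{t\to\pm\infty}e^{itH}\,\Gamma\,e^{-itH}\,\Omega^\pm f=\pm\,\Omega^\pm\nu f.
\end{equation}

2. Let $f,g\in L^\infty(I,\C^J)$ and
\[
\mathcal I(t)=\big\langle e^{-itH}\Omega^+f,\ \Gamma\,e^{-itH}\Omega^-g\big\rangle.
\]
By part (a), $\Omega^-g=\Omega^+Sg$. So \eqref{asymptotic} gives $\mathcal I(+\infty)=\lr{f,\nu Sg}$ and $\mathcal I(-\infty)=-\lr{f,S\nu g}$. With $T=iP[H,\Gamma]P$, we obtain
\begin{equation}\label{identity}
\lr{f,(\nu S+S\nu)g}=\int_\R\big\langle\Omega^+e^{-itE}f,\ T\,\Omega^-e^{-itE}g\big\rangle\,dt.
\end{equation}

3. We estimate the right side as in trace class scattering theory; compare \cite{Yaf}. For $u\in L^2(\R^2)$, Plancherel's theorem gives
\[
\int_\R\big|\lr{u,\Omega^\pm e^{-itE}g}\big|^2dt=2\pi\int_I\big|\overline{(\Omega^\pm)^*u}\cdot g\big|^2dE\le2\pi\|u\|_2^2\,\|g\|_\infty^2.
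\]
Insert the singular value decomposition of $T$ in \eqref{identity}, and apply the Cauchy--Schwarz inequality in $t$. This yields
\[
\big|\lr{f,(\nu S+S\nu)g}\big|\le2\pi\,\|f\|_\infty\|g\|_\infty\|T\|_\tr.
\]
The $(l,j)$ entry of $\nu S+S\nu$ is $(\nu_l+\nu_j)S_{lj}$. Let $g$ be the $j$-th basis vector, and let $f$ be the $l$-th basis vector times the phase of $S_{lj}(E)$. If $\nu_l=\nu_j$, we find
\[
\int_I|S_{lj}(E)|\,dE\le\pi\|T\|_\tr\le C\delta^3\eps^{1/2}\A(Q),
\]
by Proposition \ref{key}. Since $|I|=2a\delta$, the proof is complete. \qed

\section{Reflection by a weak defect}\label{weak}

We prove Theorem \ref{born}. Both leads have the Hamiltonian $H_\sharp=H^0+\delta m_\sharp W$, and $H=H_\sharp+\delta q$. Since $|S_{11}|=|S_{22}|$, we may take $e_1=-\tau$. Then $F:=F_1^-$ has kernel $\phi$, and $F_1^+$ has kernel $\overline\phi$.

Let $\Omega$ be the restriction of $\Omega^-$ to the first component. By \eqref{Linf}, applied to $H$ and to $H_\sharp$, the operators $\Omega$, $F$ and $F_1^+$ have norm at most $C\delta$ from $L^2(I)$ to $L^\infty$. In particular $\Omega$ has a kernel $\psi(E,x)$, with $\int_I|\psi(E,x)|^2dE\le C\delta^2$.

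1. For $f,g\in L^\infty(I)$, the function $\lr{e^{-itH_\sharp}F_1^+f,\ e^{-itH}\Omega g}$ tends to $\lr{f,rg}$ as $t\to+\infty$. It tends to $\lr{F_1^+f,Fg}=0$ as $t\to-\infty$. Integrating its derivative, and using Plancherel's theorem in $t$, we obtain
\begin{equation}\label{Tmatrix}
r(E)=-2\pi i\,\delta\int_{\R^2}q(x)\,\phi(E,x)\,\psi(E,x)\,dx\qquad\text{for almost every }E.
\end{equation}
It remains to compare $\psi$ with $\phi$.

2. Let $\|g\|_\infty\le1$ and $u=(\Omega-F)g$. Since $\Omega$ and $F$ are isometries, $\|u\|_2^2=2\operatorname{Re}\lr{\Omega g,u}$. By Duhamel's formula, the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{L2}
\begin{aligned}
\|u\|_2^2&\le2\delta\int_{-\infty}^0\big|\lr{\Omega e^{-itE}g,\ qFe^{-itE}g}\big|\,dt\\
&\le4\pi\delta\,\|q\|_{L^1}\|\Omega\|_{2\to\infty}\|F\|_{2\to\infty}\le C\delta^3R^2.
\end{aligned}
\end{equation}

3. Let $\Theta$ be the norm of $\Omega-F$ from $L^\infty(I)$ to $L^\infty(\R^2)$. It is finite, and it equals $\sup_x\int_I|\psi-\phi|\,dE$. The function $u$ satisfies
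\[
(H^0-E_D)u=(\Omega-F)\big((E-E_D)g\big)-\delta Qu-\delta qFg,
\]
and $\|Fg\|_\infty\le C\delta^{3/2}$. Write $u=\Pi_{r_1}u+G_{r_1}(H^0-E_D)u$, with $r_1=C_1\delta$.

By \eqref{near} and \eqref{L2}, the first term is at most $CC_1\delta^{5/2}R$ in $L^\infty$. By \eqref{Gr}, the first two terms of the equation contribute at most $C\Theta/C_1$. By \eqref{kernel}, the last one contributes at most
\[
C\delta^{5/2}\sup_x\sum_{|\lambda|\le R+C}\lr{x-\lambda}^{-1}\le C\delta^{5/2}R.
\]
Taking $C_1$ large, we conclude that $\Theta\le C\delta^{5/2}R$.

4. By Proposition \ref{modes}(c), $|\phi|\le C\delta^{1/2}$. So replacing $\psi$ by $\phi$ in \eqref{Tmatrix} changes $r$ by at most $C\delta^{3/2}R^2\,\Theta/|I|\le C\delta^3R^3$, on average over $I$.

For the sharp wall, $\alpha_0(s)=(\var/\vF)^{1/2}e^{-\var|s|/\vF}z_0$. Hence, on $\DD(0,R)$ and up to a unimodular factor depending on $E$,
\[
\phi(E,x)^2=\frac{\var\,\delta}{2\pi\vF^2}\Big(\Phi_0(x)^2+O(\delta R)+o(1)\Big).
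\]
Substituting this in \eqref{Tmatrix} proves Theorem \ref{born}. \qed

\end{document}
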